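\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\sc #1. }}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Phase Ordering for the Stochastic Ising Model in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the stochastic Ising model on $\Z^d$, each spin is resampled at rate one given its neighbours, at inverse temperature $\beta$. Suppose that the initial spins are independent, each being plus with probability $p$. We prove that for every $d\geq3$ there is $p_0<1$, not depending on $\beta$, such that the process converges to the plus phase whenever $p\geq p_0$. At low temperatures the error at large times $t$ is at most $\exp(-(\log t)^\alpha)$, for every $\alpha<(d-1)/(d-2)$. Convergence was known at zero temperature, by Fontes, Schonmann and Sidoravicius, and in two dimensions, by Gheissari and Sly. The proof adapts Holroyd's method of hierarchies from bootstrap percolation.
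\end{abstract}

\section{Introduction}

Our subject is the heat-bath Glauber dynamics of the Ising model on $\Z^d$, with inverse temperature $\beta\in(0,\infty)$ and no external field. Elements of $\Z^d$ are {\em sites}, and sites at Euclidean distance 1 are {\em neighbours}. Each site carries a spin $\pm1$ and an independent Poisson clock of rate 1. Each ring of a clock carries an independent {\em mark} $U$, uniform on $[0,1]$. When the clock at $x$ rings, the spin at $x$ becomes $+1$ if
$$U\leq \frac{1}{1+e^{-2\beta h}},$$
where $h$ is the sum of the spins of the neighbours of $x$, and becomes $-1$ otherwise.

For $A\subseteq\Z^d$, let $X^A_t$ be the configuration at time $t$ when the initial set of minus spins is $A$. The same clocks and marks are used for all $A$. As $t\to\infty$, the law of $X^\emptyset_t$ converges to the {\em plus phase} $\mu^+$, and the law of $X^{\Z^d}_t$ converges to the minus phase. The two phases differ when $\beta$ exceeds the critical value. We show that a sufficiently biased random start selects the plus phase, however low the temperature.

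\begin{thm}\label{main}
For each $d\geq3$ there exists $p_0=p_0(d)<1$ with the following property. Let $\beta\in(0,\infty)$ and $p\geq p_0$, and let the initial spins be independent and equal to $+1$ with probability $p$. Then the law of the configuration at time $t$ converges weakly to $\mu^+$ as $t\to\infty$.
\end{thm}

Theorem \ref{main} comes from a stronger statement at low temperatures. Call a random set $A\subseteq\Z^d$ {\em $\epsilon$-sparse} if it is independent of the clocks and marks, and
$$P(S\subseteq A)\leq\epsilon^{|S|}\qquad\text{for all finite }S\subset\Z^d.$$

\begin{thm}\label{couple}
Let $d\geq3$ and $1<\alpha<(d-1)/(d-2)$. There exist $\epsilon>0$ and $\beta_0,t_0<\infty$, depending only on $d$ and $\alpha$, such that for all $\beta\geq\beta_0$, all $\epsilon$-sparse $A$ and all $t\geq t_0$,
$$P\Big(X^A_s(0)\neq X^\emptyset_s(0)\text{ for some }s\geq t\Big)\leq\exp\big(-(\log t)^\alpha\big).$$
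\end{thm}

Along the way we bound the speed at which the all-plus configuration relaxes. Let
$$\delta(t)=\mu^+\big(\sigma(0)=-1\big)-P\big(X^\emptyset_t(0)=-1\big)\geq0.$$

\begin{thm}\label{relax}
Let $d\geq3$. There exist $\beta_0,C<\infty$, depending only on $d$, such that for all $\beta\geq\beta_0$ and all integers $L\geq C$,
$$\delta(t)\leq e^{-L}\qquad\text{whenever}\quad\log t\geq C\beta L^{(d-2)/(d-1)}\log L.$$
\end{thm}

Fix $\beta\geq\beta_0$. By Theorems \ref{couple} and \ref{relax} and monotonicity, the mean of any local function of $X^A_t$ is within $O(\exp(-(\log t)^\alpha))$ of its mean under $\mu^+$. This is smaller than every power of $t$.

The question of which phase is reached from a biased product measure goes back at least to the open problems in \cite[Chapter IV]{liggett}. It is expected that every $p>1/2$ leads to $\mu^+$. If $1-p\leq1/(1+e^{4d\beta})$ then the product measure dominates $\mu^+$ and convergence is immediate. The difficulty is to treat a fixed $p<1$ at large $\beta$.

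At zero temperature, Fontes, Schonmann and Sidoravicius \cite{fss} proved that all spins fixate at $+1$ when $p$ is close to 1. Morris \cite{morris} showed that the threshold for this tends to $1/2$ as $d\to\infty$. At positive temperature there are results for trees \cite{cm} and random regular graphs \cite{gs-graphs,ls}. Recently Gheissari and Sly \cite{gs} proved the analogue of Theorem \ref{main} for $d=2$. Their multiscale argument takes as input a quasi-polynomial bound on the mixing time of a box with plus boundary condition. Such bounds are available in the plane \cite{lmst,gg}. For $d\geq3$, the best bound we know for a box of side $L$ at fixed large $\beta$ is $\exp(L^{d-2+o(1)})$, due to Sugimine \cite{sugimine}.

Theorem \ref{main} settles all the remaining dimensions without improving this mixing bound. To our knowledge Theorem \ref{relax} is also new. If the known mixing bounds for $d\geq3$ are inserted into the usual comparison with a finite box (see for example \cite{gsinclair}), the resulting bound on $\delta(t)$ decays more slowly than every power of $t$. We do not reach all $p>1/2$, which is open even at zero temperature, and we do not expect our rates to be optimal.

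Section \ref{secbasic} collects standard tools, and Section \ref{secorder} derives Theorem \ref{main} from Theorem \ref{couple}. Section \ref{secerosion} treats very small sets of minus spins. Sections \ref{secflat} and \ref{seccut} prepare for the proof of Theorem \ref{relax}, which is in Section \ref{secrelax}. These results are combined in Section \ref{secheal}. Hierarchies are constructed in Section \ref{sechier}, and summed over in Section \ref{secupper} to prove Theorem \ref{couple}.

Here is an outline of the argument. Its plan is the one that Holroyd \cite{holroyd} introduced to find the sharp threshold of bootstrap percolation. He showed that every internally spanned rectangle is witnessed by a {\em hierarchy}, a tree that records on a coarse scale how small seeds grew and merged. The events attached to the tree occur disjointly. Either the seeds have large total size, which is unlikely in itself, or the growth events are unlikely. The coarse scale keeps the number of trees small enough for a union bound.

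We apply this plan to the set of sites where $X^A$ and $X^\emptyset$ disagree. The seeds are initial minus spins. At a rapidly increasing sequence of times we discard the groups of seeds whose effect has vanished, and we merge the surviving groups that are close enough to interact. A group that survives until time $t$ may have diameter of order $t$ or more, and the known mixing bounds are useless for a box of that size. We therefore measure a group only by its number of seeds. The key estimate, Proposition \ref{heal}, says that any $(\log t)^\alpha$ seeds, wherever they are placed, are forgotten by time $t$ except with probability $\exp(-(\log t)^\alpha)$. So each surviving group either has many seeds or has done something unlikely. Since $\alpha>1$, either cost outweighs the polynomially many choices for its position.

The key estimate must be uniform in $\beta$, and it has two regimes. If the number $n$ of seeds is at most $e^{c\beta}$, thermal flips are rare. Bootstrap percolation then confines the minus spins to small boxes, which erode in time polynomial in $n$. For larger $n$ we use the fact that $n$ given spins are all minus under $\mu^+$ with probability at least $e^{-5d\beta n}$. This reduces the problem to Theorem \ref{relax}.

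To prove Theorem \ref{relax} we sweep a horizontal plane down through a box of side of order $L$, resampling everything above the plane at each step. By Dobrushin's rigidity theorem, the minus clusters above the plane are likely to have height $O(\log L)$, whatever lies below. Except for a set of starting configurations of probability $e^{-3L}$, they are also likely to cover an area of at most $L$, although the plane has area of order $L^{d-1}$. Such clusters can be rearranged one spin at a time at a cost $\exp(C\beta L^{(d-2)/(d-1)}\log L)$. The exceptional set is decreasing, so the FKG inequality makes it harmless for the process started from all plus.

The sweep is adapted from Martinelli \cite{martinelli} and Sugimine \cite{sugimine}, and the inequality it yields is a weak Poincar\'e inequality in the spirit of \cite{rw}. Sorting sparse defects into clusters at increasing scales is also familiar from the work of G\'acs \cite{gacs} and from \cite{fss,gs}.

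\section{Basic Notation and Results}\label{secbasic}

Throughout, $d\geq3$. Distances are measured in the $\ell^\infty$ norm. Paths, edges and components refer to the nearest-neighbour graph. The {\em height} of a site is its last coordinate, and a {\em layer} is the set of sites of a given height. The constants $C$, $c$ and $\beta_0\geq1$ depend only on $d$, and may change from one statement to the next.

For a finite set $V$ and a configuration $\xi$, let $\mu^\xi_V$ be the Gibbs measure on configurations equal to $\xi$ outside $V$. Its weights are proportional to $\exp(\beta\sum\sigma(x)\sigma(y))$, where the sum is over edges $\{x,y\}$ meeting $V$. We use the following standard facts \cite{fv,liggett}. The measure $\mu^\xi_V$ has the Markov property, satisfies the FKG inequality, and is stochastically increasing in $\xi$. The measures $\mu^+_V$ decrease to $\mu^+$ as $V$ increases to $\Z^d$, and $\mu^+$ is translation invariant and stationary for the dynamics. The dynamics with the spins outside $V$ frozen at $\xi$ is reversible for $\mu_V^\xi$. If $A\subseteq A'$ then $X^A_t\geq X^{A'}_t$, and freezing spins at $+1$ can only increase the process. Finally, under any of these measures,
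\begin{equation}\label{finiteenergy}
P\big(\sigma(x)=a\mid\text{all other spins}\big)\geq\frac1{1+e^{4d\beta}}\qquad(a=\pm1)
\end{equation}
at each site $x$ that is not frozen.

A {\em chain} of length $r\geq0$ by time $t$ is a path of distinct sites $x_0,\dots,x_r$ such that the clocks at $x_1,\dots,x_r$ ring at some times $s_1<\dots<s_r\leq t$. Every subpath of a chain is a chain.

\begin{lemma}\label{chain}
Let $r\geq15dt$. The probability that a chain of length $r$ by time $t$ starts at a given site is at most $e^{-r}$. The same holds for chains ending at a given site.
\end{lemma}

\begin{pf}
The probability is at most $(2d)^rt^r/r!\leq(2det/r)^r\leq e^{-r}$.
\end{pf}

Disagreements travel only along chains, in the following sense. Suppose that two processes follow the update rule, with the same clocks and marks, at all sites of a set $N$, and that they differ at $y$ at some time up to $t$. Then some chain by time $t$ ends at $y$ and starts either outside $N$ or at a site where the initial states differ. To find it, consider the first time the processes differ at $y$, pass to a neighbour where they already differed, and repeat. By Lemma \ref{chain} this terminates almost surely.

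For a finite set $S$, let
$$D^S_t=\{x:X^S_t(x)\neq X^\emptyset_t(x)\},\qquad\tau(S)=\inf\{t\geq0:D^S_t=\emptyset\}.$$
The set $D^S_t$ is empty for all $t\geq\tau(S)$. We call $\tau(S)$ the {\em healing time} of $S$.

\begin{lemma}\label{super}
Let $S=S_1\cup\dots\cup S_m$ be finite. Suppose there are sets $N_1,\dots,N_m$ at mutual distance at least $3$ such that $D^{S_i}_s\subseteq N_i$ for all $i$ and all $s\leq t$. Then $D^S_t=\bigcup_iD^{S_i}_t$.
\end{lemma}

\begin{pf}
Consider the process equal to $X^{S_i}$ on $N_i$ for each $i$, and equal to $X^\emptyset$ elsewhere. A site together with its neighbours meets at most one $N_i$. Hence this process follows the update rule at every site up to time $t$. Its initial set of minus spins is $S$, so it equals $X^S$.
\end{pf}

For a finite set $K$, let $\size(K)$ be the maximum, over the $d$ coordinate directions, of the number of lattice lines in that direction that meet $K$. If $K$ is connected then $\size(K)$ exceeds the diameter of $K$. We need the Peierls estimate for two configurations at once.

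\begin{lemma}\label{peierls}
Let $\beta\geq\beta_0$. Let $\sigma,\sigma'$ have laws $\mu^+_V,\mu^+_{V'}$ and be coupled in any way. Let $K$ be the component of a given site $x$ in the set of sites where at least one of $\sigma,\sigma'$ is minus. Then $P(\size(K)\geq n)\leq e^{-4n}$ for all $n\geq1$.
\end{lemma}

\begin{pf}
Call an edge {\em broken} if its ends have opposite spins. In the Edwards--Sokal coupling every broken edge is closed, and each edge is closed with conditional probability at most $2e^{-2\beta}$ given the other edges \cite{grimmett}. So $j$ given edges are all broken in $\sigma$ with probability at most $(2e^{-2\beta})^j$, and likewise in $\sigma'$.

Suppose $K\neq\emptyset$. The edges from $K$ to the infinite component of its complement form a minimal cutset separating $x$ from infinity. This cutset has $k\geq\size(K)$ edges, and there are at most $C^k$ such cutsets with $k$ edges \cite{lm}. Each of its edges is broken in $\sigma$ or in $\sigma'$, so at least half of them are broken in one of the two. The probability in question is therefore at most $\sum_{k\geq n}C^k2^{k+1}(2e^{-2\beta})^{k/2}$, which is at most $e^{-4n}$ if $\beta_0$ is large.
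\end{pf}

Let $\sigma$ have a Gibbs law in $V$, and let $V_0$ be a set containing the complement of $V$. To {\em explore from $V_0$}, reveal the spins in $V_0$, and then keep revealing the neighbours of revealed minus sites. Given what is revealed, the spins in the unrevealed set $W$ have law $\mu^+_W$. Every revealed site outside $V_0$ has a neighbour that is joined to $V_0$ by a path of minus sites.

\begin{lemma}\label{finitebox}
Let $\beta\geq\beta_0$ and $\Lambda=\{-L,\dots,L\}^d$. Then
$$\mu^+\big(\sigma(0)=-1\big)\leq\mu^+_\Lambda\big(\sigma(0)=-1\big)+2de^{-4L}.$$
\end{lemma}

\begin{pf}
Sample from $\mu^+_V$ with $V\supseteq\Lambda$, and explore from the complement of $\Lambda$. By Lemma \ref{peierls} the origin is revealed with probability at most $2de^{-4L}$. Otherwise it is minus with conditional probability $\mu^+_W(\sigma(0)=-1)\leq\mu^+_\Lambda(\sigma(0)=-1)$, since $W\subseteq\Lambda$. Now let $V$ increase to $\Z^d$.
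\end{pf}

\section{Phase Ordering}\label{secorder}

\begin{pf}[Proof of Theorem \ref{main}]
Fix any admissible $\alpha$, take $\epsilon$ and $\beta_0$ from Theorem \ref{couple}, and define $p_0$ by
$$1-p_0=\min\Big\{\epsilon,\frac1{1+e^{4d\beta_0}}\Big\}.$$
Let $A$ be the initial set of minus spins.

If $\beta\geq\beta_0$, apply Theorem \ref{couple} to the translates of $A$, which are all $\epsilon$-sparse. On any finite set, $X^A_t$ and $X^\emptyset_t$ agree with probability tending to 1. The law of $X^\emptyset_t$ tends to $\mu^+$, so the law of $X^A_t$ does too.

If $\beta<\beta_0$, let $B$ be the set of minus spins of a sample from $\mu^+$. By (\ref{finiteenergy}) we can couple $A$ and $B$, independently of the clocks and marks, so that $A\subseteq B$. Then $X^B_t\leq X^A_t\leq X^\emptyset_t$. The left side has law $\mu^+$, and the law of the right side tends to $\mu^+$.
\end{pf}

\section{Erosion}\label{secerosion}

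This section bounds the healing time of a set that is small compared with a power of $e^\beta$. We use the box-merging procedure of Aizenman and Lebowitz \cite{al} and a crude form of the erosion estimate of \cite{fss}.

\begin{prop}\label{erosion}
If $n\geq C$, $\beta\geq(d+5)^2\log n$ and $|S|\leq n$, then
$$P\big(\tau(S)>n^{d+5}\big)\leq e^{-n}.$$
\end{prop}

\begin{pf}
Put $T=n^{d+5}$ and $r=15dT$. Let $N$ be the set of sites within distance $2r$ of $S$. Let $Y$ be the process with initial minus set $S$ and with the spins outside $N$ frozen at $+1$. By Lemma \ref{chain}, except with probability $2n(2r+1)^de^{-r}$, the following two statements hold up to time $T$: the set $D^S_t$ lies within distance $r$ of $S$, and $X^S_t=Y_t$ within distance $r$ of $S$. In that case, if $Y$ is all plus at some time up to $T$, then $\tau(S)\leq T$, because $X^S\leq X^\emptyset$.

Let $q=1/(1+e^{4\beta})$. Call a ring {\em hot} if its mark is outside $[q,1-q]$, and {\em cold} otherwise. Hot and cold rings form independent Poisson processes. A cold ring sets the spin to the majority value among its neighbours, and in a tie it gives $+1$ exactly when $U\leq1/2$. The number of hot rings in $N$ up to time $T$ is Poisson with mean $2q|N|T\leq1$. So it is at most $2n$ except with probability $1/(2n)!$. Condition on the hot rings, and assume there are at most $2n$ of them.

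Regard each site of $S$, and each site of one of these hot rings, as a box with side 1. While two boxes are within distance 2 of each other, replace them by the smallest box containing both. The sum over boxes of one plus the longest side never increases. We end with at most $3n$ boxes, with sides at most $6n$ and at mutual distance at least 3. A site outside the boxes has at most one neighbour in their union, so a cold ring leaves it plus. Hence all minus spins of $Y$ stay inside the boxes up to time $T$.

Some subinterval of $[0,T]$ of length $T/(2n+1)$ has no hot rings in $N$. We study one box during this interval. By monotonicity we may assume that none of its sites is frozen. Divide it into rows parallel to the unit vector $e_1$, ordered lexicographically by the other coordinates. Suppose that the first $i\geq0$ rows are entirely plus. If $x$ is in one of the first $i+1$ rows, its neighbours $x-e_2,\dots,x-e_d$ are plus. If $x$ is in one of the first $i$ rows, then $x\pm e_1$ are plus as well. Such a site has at least $d+1$ plus neighbours, so the first $i$ rows stay plus.

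Let $y$ be the number of consecutive plus sites at the start of row $i+1$. Until the row is full, $y$ increases whenever site $y+1$ of the row has a ring with $U\leq1/2$. It can decrease only by 1, and only when site $y$ has a ring with $U>1/2$. These two kinds of ring have the same rate $(1-2q)/2\geq1/4$. Therefore $y^2$ has drift at least $1/4$, and the row fills in mean time at most $4(6n)^2$.

Summing over rows and boxes, from any state with all minus spins in the boxes, the mean time to reach all plus is at most $u=12n(6n)^{d+1}$. Each period of length $2u$ thus succeeds with conditional probability at least $1/2$. Our interval contains at least $cn^2$ such periods. Altogether,
$$P(\tau(S)>T)\leq2n(2r+1)^de^{-r}+\frac1{(2n)!}+2^{-cn^2},$$
which is at most $e^{-n}$ for large $n$.
\end{pf}

\section{Flat Interfaces}\label{secflat}

We use Dobrushin's theorem on the rigidity of the interface \cite{dobrushin}. See \cite{hkz} for a treatment in all dimensions $d\geq3$, and \cite{gl} for a modern account.

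\begin{thm}[Dobrushin]\label{rigid}
Let $\beta\geq\beta_0$ and $L,H\geq1$, and let $M$ be sufficiently large given these. Let $\omega$ have the Gibbs law in
$$V=\{-L,\dots,L\}^{d-1}\times\{-M,\dots,M\}$$
with boundary condition $+1$ at positive heights and $-1$ at all other heights. With probability at least $1-CL^{d-1}e^{-cH}$, no path in $\Z^d$ on which $\omega$ is constant joins height $-H$ to height $H$.
\end{thm}

The usual formulation concerns the interface in the limit $M\to\infty$. This is a surface, made of faces dual to broken edges, that separates the top of $\Z^d$ from the bottom and is flat outside $V$. Above any given point, its distance from the middle plane has an exponential tail, uniformly in $L$ and in $\beta\geq\beta_0$. A union bound confines it strictly between heights $-H$ and $H$, and then no constant path can join these heights. The last event depends on finitely many spins, so the bound passes to large finite $M$.

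From here to the end of Section \ref{secrelax}, let $\beta\geq\beta_0$, let $L$ be large, and put
$$\Lambda=\{-L,\dots,L\}^d,\qquad\Lambda_i=\{x\in\Lambda:x_d>i\}\quad(-L-1\leq i\leq L).$$
Fix an integer $H\leq C\log L$ large enough that the error probability in Theorem \ref{rigid} is at most $L^{-2}$, and also
\begin{equation}\label{hchoice}
|\Lambda|e^{-4H}\leq L^{-2}.
\end{equation}

\begin{lemma}\label{flat}
Let $\xi$ be any configuration that is plus outside $\Lambda$, and let $\eta$ have law $\mu^\xi_{\Lambda_i}$. Then $\eta$ can be coupled with a configuration $\tilde\eta$ of law $\mu^+_V$, for some finite $V$, so that with probability at least $1-L^{-2}$ we have $\eta\geq\tilde\eta$ at all heights greater than $i+2H$.
\end{lemma}

\begin{pf}
Take $V$ and $\omega$ from Theorem \ref{rigid}, translated vertically by $i+H$, with $M$ so large that $V\supseteq\Lambda$. Let $F$ be the event that no path on which $\omega$ is constant joins heights $i$ and $i+2H$. Then $P(F)\geq1-L^{-2}$.

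First we compare $\eta$ with $\omega$. Reveal $\omega$ at the sites of $V$ of height at most $i$, and then keep revealing the sites of $V$ that neighbour a revealed {\em plus} site of $V$. Let $W$ be the set of unrevealed sites of $\Lambda$, so that $W\subseteq\Lambda_i$. On $F$, the set $W$ contains all sites of $\Lambda$ above height $i+2H$. A site outside $W$ with a neighbour in $W$ either lies outside $\Lambda$, where $\eta=+1$, or is revealed and has $\omega=-1$. So the boundary condition of $W$ in $\eta$ is always at least that in $\omega$. Given the revealed spins, we can therefore sample $\eta$ with its prescribed law so that $\eta\geq\omega$ on $W$. The same inequality is trivial outside $\Lambda$.

Next we compare $\omega$ with $\mu^+_V$. Explore $\omega$ afresh, as in Section \ref{secbasic}, from the set of sites that lie outside $V$ or have height at most $i$. Every minus site outside $V$ is joined to a height at most $i$ by a vertical path of minus sites. So on $F$ the unrevealed set $W'$ contains all sites of $V$ above height $i+2H$. Since $\mu^+_{W'}$ dominates $\mu^+_V$, we can sample $\tilde\eta$ with law $\mu_V^+$ so that $\omega\geq\tilde\eta$ on $W'$. Outside $V$ and above height $i+2H$ we have $\omega=+1$.

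Join the two couplings along $\omega$. On $F$ we obtain $\eta\geq\omega\geq\tilde\eta$ above height $i+2H$.
\end{pf}

\section{Cutwidth}\label{seccut}

The {\em cutwidth} $\cw(K)$ of a finite set of sites $K$ is the least $w$ for which $K$ can be ordered so that at most $w$ edges join any initial segment to the rest of $K$. It cannot increase on passing to a subset. The cutwidth of a set is the largest cutwidth of its components.

\begin{lemma}\label{cutwidth}
If $K$ meets at most $L$ vertical lines and lies in $h$ consecutive layers, then $\cw(K)\leq ChL^{(d-2)/(d-1)}$.
\end{lemma}

\begin{pf}
Let $m=\lceil L^{1/(d-1)}\rceil$. Partition $\Z^d$ periodically into vertical prisms whose cross-sections are cubes of side $m$. By averaging over translates of the partition, we can arrange that at most $d|K|/m\leq dhL/m$ edges within $K$ join different prisms. List $K$ one prism at a time, and lexicographically within each prism. In the lexicographic order on an $m\times\dots\times m\times h$ box, the ranks of two neighbours differ by at most $m^{d-2}h$. So at most $dm^{d-2}h$ edges inside a prism cross any cut. Hence $\cw(K)\leq dhL/m+dm^{d-2}h$.
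\end{pf}

For $\pi=\mu^\xi_V$, the Dirichlet form of the dynamics in $V$ is
$$\E_\pi(f)=\frac12\sum_\zeta\sum_{x\in V}\pi(\zeta)c(x,\zeta)\big(f(\zeta^x)-f(\zeta)\big)^2.$$
Here $\zeta^x$ is $\zeta$ with the spin at $x$ reversed, and $c(x,\zeta)\geq e^{-4d\beta}/2$ is the rate of that flip. The next lemma is the canonical path argument of \cite{js,bkmp}, with the order of the flips allowed to depend on the set of disagreements.

\begin{lemma}\label{paths}
Let $\eta,\eta'$ be independent with law $\pi=\mu^\xi_V$, and let $K=\{x:\eta(x)\neq\eta'(x)\}$. For every function $f$ and every $w\geq0$,
$$E\Big[\big(f(\eta)-f(\eta')\big)^2;\ \cw(K)\leq w\Big]\leq4|V|e^{4\beta(w+d)}\E_\pi(f).$$
\end{lemma}

\begin{pf}
Fix an optimal order for every subset of $V$. Go from $\eta$ to $\eta'$ by flipping the sites of $K$ in order. By the Cauchy--Schwarz inequality, $(f(\eta)-f(\eta'))^2$ is at most $|V|$ times the sum of $(f(\zeta^x)-f(\zeta))^2$ over the steps $\zeta\to\zeta^x$ of this path.

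At such a step, $\zeta$ equals $\eta'$ on the sites of $K$ before $x$, and equals $\eta$ elsewhere. Let $\zeta'$ be defined in the same way with $\eta$ and $\eta'$ exchanged. An edge contributes equally to $\pi(\eta)\pi(\eta')$ and to $\pi(\zeta)\pi(\zeta')$, unless it joins a site of $K$ before $x$ to the rest of $K$. So if $\cw(K)\leq w$ then
$$\pi(\eta)\pi(\eta')\leq e^{4\beta w}\pi(\zeta)\pi(\zeta').$$
The configurations $\zeta$ and $\zeta'$ differ exactly on $K$. Thus $(\zeta,x,\zeta')$ determines $K$, its order, and the pair $(\eta,\eta')$. Summing over $\zeta'$, the expectation is at most
$$|V|e^{4\beta w}\sum_{\zeta,x}\pi(\zeta)\big(f(\zeta^x)-f(\zeta)\big)^2.$$
The lower bound on the rates completes the proof.
\end{pf}

\section{Relaxation}\label{secrelax}

In this section we prove Theorem \ref{relax}. Write $\mu=\mu^+_\Lambda$.

\begin{prop}\label{poincare}
There exists $T\leq\exp(C\beta L^{(d-2)/(d-1)}\log L)$ such that every increasing function $f\geq0$ with $\mu(f)=1$ satisfies
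$$\Var_\mu(f)\leq2T\E_\mu(f)+10e^{-3L}.$$
\end{prop}

\begin{pf}
Let $\sigma$ have law $\mu$. For $-L-1\leq i\leq L$ let $\sigma_i$ have law $\mu^\sigma_{\Lambda_i}$, independently given $\sigma$. Each $\sigma_i$ has law $\mu$. Also $\sigma_L=\sigma$, while $\sigma_{-L-1}$ is independent of $\sigma$. Given the spins of $\sigma$ outside $\Lambda_{i-1}$, the configurations $\sigma_i$ and $\sigma_{i-1}$ are independent, and both have law $\mu^\sigma_{\Lambda_{i-1}}$.

For $-L\leq i\leq L$, let $M_i$ be the set of sites of $\Lambda_{i-1}$ at which $\sigma_i$ or $\sigma_{i-1}$ is minus. It contains all sites where the two differ. Call the sequence $(\sigma_i)$ {\em wide} if some $M_i$ has a component of size at least $L$. Call it {\em tall} if some $M_i$ has a component that meets more than $3H+1$ layers. Let $G$ be the event that it is neither wide nor tall.

By Lemma \ref{cutwidth}, on $G$ every $M_i$ has cutwidth at most $w=CHL^{(d-2)/(d-1)}$. Apply Lemma \ref{paths} to $\sigma_i,\sigma_{i-1}$, given the spins outside $\Lambda_{i-1}$. The conditional Dirichlet form has mean at most $\E_\mu(f)$. By the Cauchy--Schwarz inequality over the $2L+1$ steps,
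\begin{equation}\label{sweep}
E\Big[\big(f(\sigma)-f(\sigma_{-L-1})\big)^2;\ G\Big]\leq\frac T4\,\E_\mu(f),
\end{equation}
where $T=16(2L+1)^{d+2}e^{4\beta(w+d)}$. This $T$ satisfies the stated bound.

We claim that
\begin{equation}\label{tall}
P(\text{tall}\mid\sigma)\leq\frac18\qquad\text{for {\em every} }\sigma.
\end{equation}
Fix $\sigma$ and $i$. The set $M_i$ lies at heights at least $i$. If one of its components meets more than $3H+1$ layers, then that component contains a path that meets $H$ layers and stays above height $i+2H$. By Lemma \ref{flat}, except with probability $2L^{-2}$, each of $\sigma_i,\sigma_{i-1}$ dominates a sample with plus boundary condition above that height. By Lemma \ref{peierls} for these two samples, and (\ref{hchoice}), such a path exists with probability at most $3L^{-2}$ in total. Summing over $i$ proves (\ref{tall}) for large $L$.

Now let
$$\mathcal B=\big\{\sigma:P(\text{wide}\mid\sigma)>1/8\big\}.$$
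By Lemma \ref{peierls} and Markov's inequality,
$$\mu(\mathcal B)\leq8(2L+1)^{d+1}e^{-4L}\leq e^{-3L}.$$
Being wide is a decreasing property of $(\sigma_i)$, and the conditional law of this sequence is stochastically increasing in $\sigma$. Hence $\mathcal B$ is a decreasing event.

Let $a$ be a median of $f$ under $\mu$, so that $0\leq a\leq2$. Suppose $\sigma\notin\mathcal B$. Then $P(G\mid\sigma)\geq3/4$ by (\ref{tall}). Since $\sigma_{-L-1}$ is independent of $\sigma$, the number $a$ lies weakly between $f(\sigma)$ and $f(\sigma_{-L-1})$ with conditional probability at least $1/2$. Both events occur with conditional probability at least $1/4$, so
$$\big(f(\sigma)-a\big)^2\leq4E\Big[\big(f(\sigma)-f(\sigma_{-L-1})\big)^2\mathbf 1_G\ \Big|\ \sigma\Big].$$
By (\ref{sweep}), the complement of $\mathcal B$ contributes at most $T\E_\mu(f)$ to $\mu((f-a)^2)$.

On $\mathcal B$ we use $(f-a)^2\leq f^2+4$. Since $f^2$ is increasing and $\mathcal B$ is decreasing, the FKG inequality bounds this contribution by $\mu(\mathcal B)(\mu(f^2)+4)$. Therefore
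$$\Var_\mu(f)\leq\mu\big((f-a)^2\big)\leq T\E_\mu(f)+e^{-3L}\big(\Var_\mu(f)+5\big),$$
and the proposition follows on rearranging.
\end{pf}

\begin{pf}[Proof of Theorem \ref{relax}]
Let $Y$ be the dynamics in $\Lambda$ with the outside spins frozen at $+1$, started from the all-plus configuration $\oplus$. Let $f_t$ be the density of the law of $Y_t$ with respect to $\mu$. By reversibility, $f_t(\sigma)$ is the probability of going from $\sigma$ to $\oplus$ in time $t$, divided by $\mu(\oplus)$. So $f_t$ is increasing, and Proposition \ref{poincare} gives
$$\frac d{dt}\Var_\mu(f_t)=-2\E_\mu(f_t)\leq-\frac1T\Big(\Var_\mu(f_t)-10e^{-3L}\Big).$$
As $\oplus$ is the most likely configuration, $\Var_\mu(f_0)\leq1/\mu(\oplus)\leq2^{|\Lambda|}$. Hence $\Var_\mu(f_t)\leq11e^{-3L}$ for $t\geq T(|\Lambda|+3L)$. For such $t$, the law of $Y_t$ is within $4e^{-3L/2}$ of $\mu$ in total variation. Since $X^\emptyset_t\leq Y_t$, Lemma \ref{finitebox} yields
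$$\delta(t)\leq4e^{-3L/2}+2de^{-4L}\leq e^{-L}.$$
Finally, $\log(T(|\Lambda|+3L))\leq C\beta L^{(d-2)/(d-1)}\log L$.
\end{pf}

\section{Healing}\label{secheal}

We now combine Proposition \ref{erosion} and Theorem \ref{relax}. In the application it is essential that $t_*$ below depends neither on $\beta$ nor on the positions of the sites of $S$.

\begin{prop}\label{heal}
Let $1<\gamma<(d-1)/(d-2)$. There exists $t_*=t_*(d,\gamma)$ such that if $\beta\geq\beta_0$, $t\geq t_*$ and $|S|\leq(\log t)^\gamma$, then
$$P\big(\tau(S)>t\big)\leq\exp\big(-(\log t)^\gamma\big).$$
\end{prop}

\begin{pf}
Let $n=\lceil(\log t)^\gamma\rceil$. If $\beta\geq(d+5)^2\log n$, the claim follows from Proposition \ref{erosion}, because $n^{d+5}\leq t$ for large $t$.

Suppose instead that $\beta<(d+5)^2\log n$, so that $\beta=O(\log\log t)$. Fix $\gamma'$ with $\gamma<\gamma'<(d-1)/(d-2)$, and let $L=\lceil(\log t)^{\gamma'}\rceil$. For $t$ large in terms of $d$ and $\gamma$, Theorem \ref{relax} gives $\delta(t)\leq e^{-L}$.

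Let $B$ be the set of minus spins of a sample from $\mu^+$, independent of the clocks and marks. By stationarity and monotonicity, $X^B_t(x)\neq X^\emptyset_t(x)$ with probability exactly $\delta(t)$ at each site $x$. This disagreement occurs whenever $S\subseteq B$ and $x\in D^S_t$, and these two events are independent. By (\ref{finiteenergy}) we have $P(S\subseteq B)\geq e^{-5d\beta n}$. Hence
$$P(x\in D^S_t)\leq e^{5d\beta n}\delta(t).$$
Put $r=\lceil15dt\rceil$. By Lemma \ref{chain},
$$P(\tau(S)>t)\leq ne^{-r}+n(2r+1)^de^{5d\beta n-L}.$$
Both $\beta n$ and $\log r$ are $o(L)$ as $t\to\infty$, uniformly in the present range of $\beta$. So the right side is at most $e^{-n}$ for large $t$.
\end{pf}

\section{Hierarchies}\label{sechier}

Let $\alpha$ be as in Theorem \ref{couple}, fix $\gamma$ with $\alpha<\gamma<(d-1)/(d-2)$, and let $\beta\geq\beta_0$. For a large constant $\kappa$ and $j\geq1$, define
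$$t_j=\exp(2^j\kappa),\qquad r_j=\lceil15dt_j\rceil,\qquad a_j=(\log t_j)^\gamma,\qquad b_j=\frac{a_j}{4j^2}.$$
We shall also use the weights
$$u_j=2^{-j-4}\quad(j\geq0),\qquad v_j=2^{-j}(40r_j+1)^{-d}\quad(j\geq1).$$
Choose $\kappa$, depending only on $d$ and $\gamma$, so that $t_1\geq t_*$ and for all $j\geq1$,
\begin{equation}\label{kappa}
\big(r_j^de^{-r_j}\big)^{1/5^d}\leq e^{-a_j}\leq42^{-d}\qquad\text{and}\qquad e^{-b_j}\leq u_jv_{j+1}.
\end{equation}
The last condition is where $\gamma>1$ is needed: $b_j=(2^j\kappa)^\gamma/(4j^2)$, whereas $-\log(u_jv_{j+1})\leq C2^j\kappa$.

In an infinite lattice there are places where information travels unusually quickly, and a hierarchy has to record them. Call a site $z\in r_j\Z^d$ {\em $j$-fast} if some chain of length $r_j$ by time $t_j$ starts in $z+\{0,\dots,r_j-1\}^d$. This event has probability at most $r_j^de^{-r_j}$, and it depends only on the clocks within distance $2r_j$ of $z$. Among any $n$ sites of $r_j\Z^d$, at least $n/5^d$ are congruent to each other modulo $5r_j$. So by (\ref{kappa}),
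\begin{equation}\label{fast}
P(\text{$n$ given sites of $r_j\Z^d$ are all $j$-fast})\leq e^{-a_jn}.
\end{equation}

A {\em point} is a pair $(x,j)$, where either $j=0$ and $x\in\Z^d$, or $j\geq1$ and $x\in r_j\Z^d$. We call $j$ its {\em level}. Distances between points are distances between their sites. Given the initial set $A$, a point $(x,0)$ is {\em present} if $x\in A$. A point $(x,j)$ with $j\geq1$ is present if $x$ is $j$-fast. The {\em seeds} of a set $Q$ of points are the sites of
$$Q^\circ=\{x:(x,0)\in Q\}.$$
The {\em $j$-components} of a set of points are its components in the graph that joins points at distance at most $20r_j$.

For a finite non-empty set $Q$ of points, say that $Q$ is {\em $j$-shielded} if no chain of length $r_j$ by time $t_j$ starts at a site $y$ with $r_j\leq\dist(y,Q)\leq8r_j$. Define the event
$$E_j(Q)=\{Q\text{ is $j$-shielded and }\tau(Q^\circ)>t_j\}.$$

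\begin{lemma}\label{shield}
{\ }
\begin{enumerate}
\item[\rm(i)] If $Q$ is $j$-shielded, then $D^{Q^\circ}_t$ lies within distance $2r_j$ of $Q$ for all $t\leq t_j$.
\item[\rm(ii)] The event $E_j(Q)$ depends only on the clocks and marks within distance $9r_j$ of $Q$.
\end{enumerate}
\end{lemma}

\begin{pf}
A chain from $Q^\circ$ to a site at distance more than $2r_j$ from $Q$ passes through a site at distance exactly $r_j$, and then takes at least $r_j$ more steps. This proves (i).

Let $N$ be the set of sites within distance $9r_j$ of $Q$. Being $j$-shielded depends only on the clocks in $N$. If $Q$ is $j$-shielded, then no chain by time $t_j$ leads from outside $N$ to within distance $2r_j$ of $Q$, since it would take more than $r_j$ steps after passing distance $8r_j$. So within distance $2r_j$ of $Q$, the configurations $X^{Q^\circ}_{t_j}$ and $X^\emptyset_{t_j}$ are unchanged when the clocks outside $N$ are switched off. By (i), their values there determine whether $\tau(Q^\circ)>t_j$.
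\end{pf}

A {\em hierarchy of height $k\geq1$} is a finite set $\HH$ of points of levels at most $k$ that has at least one seed and exactly one $k$-component. Let $\HH_j$ be the set of its points of level at most $j$. For $1\leq j\leq k$, the {\em $j$-clusters} of $\HH$ are the $j$-components of $\HH_j$. Each $j$-cluster with $j<k$ lies in a single $(j+1)$-cluster, so the clusters form a tree with root $\HH$. We say that $\HH$ {\em occurs} if
\begin{enumerate}
\item[(a)] all its points are present, and
\item[(b)] $E_j(Q)$ occurs for each $1\leq j\leq k$ and each $j$-cluster $Q$.
\end{enumerate}

\begin{prop}\label{hier}
Let $A$ be finite. Almost surely, for every $k\geq1$ there is a set $A_k\subseteq A$ such that
\begin{enumerate}
\item[\rm(i)] $X^A_t=X^{A_k}_t$ for all $t\geq t_k$;
\item[\rm(ii)] each site of $A_k$ is a seed of some hierarchy of height $k$ that occurs.
\end{enumerate}
\end{prop}

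\begin{pf}
We construct finite sets of points $B_0,B_1,\dots$, starting with $B_0=A\times\{0\}$. At stage $j\geq1$, add to $B_{j-1}$ all present points of level $j$, and form the $j$-components of the resulting set. Say that a component $Q$ {\em survives} stage $j$ if $\tau(Q^\circ)>t_j$. Let $B_j$ be the union of the surviving components, and put $A_j=B_j^\circ$.

All these components are almost surely finite. Indeed, a point of level $j$ has at most $41^d$ points of that level within distance $20r_j$, so (\ref{kappa}) and (\ref{fast}) exclude infinite paths of present points. A component without seeds does not survive. Hence $B_j$ is finite.

Every component $Q$ at stage $j$ is $j$-shielded. To see this, suppose that a forbidden chain starts at $y$. Then there is a $j$-fast site $z$ at distance less than $r_j$ from $y$. The point $(z,j)$ is within distance $9r_j$ of $Q$, so it belongs to $Q$. This contradicts $\dist(y,Q)\geq r_j$.

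Distinct components are more than $20r_j$ apart. By Lemma \ref{shield} (i) we may apply Lemma \ref{super}, once to all components with seeds and once to the surviving ones. This gives
$$D^{A_{j-1}}_{t_j}=\bigcup_{Q\text{ survives}}D^{Q^\circ}_{t_j}=D^{A_j}_{t_j}.$$
So $X^{A_{j-1}}$ and $X^{A_j}$ agree at time $t_j$, and therefore at all later times. Since $A_0=A$, part (i) follows by induction.

For (ii), let $\HH$ be a component that survives stage $k$. It is a hierarchy of height $k$, and its points are present. We claim that for each $1\leq j\leq k$, the set $\HH_j$ is a union of components that survived stage $j$. This is clear for $j=k$. Suppose it holds for some $j\geq2$, and let $Q$ be one of these components. The points of $Q$ of level less than $j$ are those of $Q\cap B_{j-1}$. Since $r_{j-1}\leq r_j$, a component that survived stage $j-1$ is either contained in $Q$ or disjoint from it. So the claim holds for $j-1$.

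The components that survived stage $j$ are more than $20r_j$ apart. By the claim, those contained in $\HH_j$ are exactly the $j$-clusters of $\HH$. Each is $j$-shielded and survived, so (b) holds.
\end{pf}

\section{Upper Bound}\label{secupper}

It remains to bound the probability of each hierarchy and to add up. Define $\epsilon$ by
\begin{equation}\label{eps}
e\epsilon=u_0v_1,
\end{equation}
and let $A$ be $\epsilon$-sparse. Note that $\epsilon$ does not depend on $\beta$. For a hierarchy $\HH$ of height $k$, let $n_j$ be the number of its points of level $j$, and let $m_j$ be the number of its $j$-clusters. Thus $m_k=1$. We also put $m_0=n_0$.

\begin{lemma}\label{onehier}
Every hierarchy $\HH$ of height $k$ satisfies
$$P(\HH\text{ occurs})\leq(e\epsilon)^{n_0}\prod_{j=1}^ke^{-b_j(m_j+n_j)}.$$
\end{lemma}

\begin{pf}
Fix $j$. By Lemma \ref{shield} (ii), the events $E_j(Q)$ for different $j$-clusters $Q$ depend on disjoint sets of sites, so they are independent. At most $n_0/a_j$ of these clusters have more than $a_j$ seeds. For each of the others, $P(E_j(Q))\leq e^{-a_j}$ by Proposition \ref{heal}. Hence
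\begin{equation}\label{level}
P\big(E_j(Q)\text{ occurs for all $j$-clusters }Q\big)\leq e^{n_0-a_jm_j}.
\end{equation}
By (\ref{fast}), the points of level $j$ are all present with probability at most $e^{-a_jn_j}$.

We now have $2k$ events, which need not be independent of each other. However, for any events $F_i$ and any $\theta_i>0$ with $\sum\theta_i\leq1$,
$$P\Big(\bigcap_iF_i\Big)\leq\min_iP(F_i)\leq\prod_iP(F_i)^{\theta_i}.$$
Give the exponent $1/(4j^2)$ to both events of level $j$. These exponents sum to less than 1. So the $2k$ events all occur with probability at most $e^{n_0}\prod_je^{-b_j(m_j+n_j)}$. They depend only on the clocks and marks. Independently of them, the seeds all lie in $A$ with probability at most $\epsilon^{n_0}$.
\end{pf}

\begin{lemma}\label{allhier}
For every site $x$ and every $k\geq1$, the probability that $x$ is a seed of some hierarchy of height $k$ that occurs is at most $e^{-b_k}$.
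\end{lemma}

\begin{pf}
Let $\HH$ be a hierarchy of height $k$ with $x$ as a seed. We build a spanning tree on its points in $k$ rounds. At the start of round $j$ there are $m_{j-1}$ trees, which together span $\HH_{j-1}$. Add the $n_j$ points of level $j$. Then add links, each joining points at distance at most $20r_j$, until each $j$-cluster is spanned by one tree. Call these the links of {\em type} $j$. Their number is $\ell_j\leq m_{j-1}+n_j$.

By (\ref{kappa}) we have both $e^{-b_j}\leq v_{j+1}$ and $e^{-b_j}\leq u_jv_j$. Insert these bounds and (\ref{eps}) into Lemma \ref{onehier}, keeping the factor $e^{-b_km_k}=e^{-b_k}$. This gives
\begin{align*}
P(\HH\text{ occurs})&\leq e^{-b_k}(u_0v_1)^{n_0}\prod_{j=1}^{k-1}v_{j+1}^{m_j}\prod_{j=1}^k(u_jv_j)^{n_j}\\
&\leq e^{-b_k}\prod_{j=0}^ku_j^{n_j}\prod_{j=1}^kv_j^{\ell_j}.
\end{align*}
Apart from $e^{-b_k}$, there is one factor $u_j$ for each point of level $j$, and one factor $v_j$ for each link of type $j$. Call their product the weight of the tree.

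Root the tree at $(x,0)$ and order the children of each vertex. Then $\HH$ is determined by the resulting plane tree, the level of each vertex, and the type and displacement of each link. There are at most $4^N$ plane trees with $N$ vertices, and a link of type $j$ has at most $(40r_j+1)^d$ possible displacements. Since
$$\sum_{j\geq0}u_j=\frac18\qquad\text{and}\qquad\sum_{j\geq1}(40r_j+1)^dv_j=1,$$
the total weight of all such labelled trees is at most $\sum_{N\geq1}4^N8^{-N}=1$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{couple}]
Let $F_k$ be the event that $X^A_s(0)\neq X^\emptyset_s(0)$ for some $s\in[t_k,t_{k+1}]$. Suppose first that $A$ is contained in a fixed finite box. By Proposition \ref{hier} (i), on $F_k$ there is a chain by time $t_{k+1}$ from $A_k$ to the origin. Either it has length at least $r_{k+1}$, or $A_k$ has a site within distance $r_{k+1}$ of the origin. By Lemma \ref{chain}, Proposition \ref{hier} (ii) and Lemma \ref{allhier},
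\begin{equation}\label{final}
P(F_k)\leq e^{-r_{k+1}}+(2r_{k+1}+1)^de^{-b_k}.
\end{equation}

For general $A$, the set $A\cap\{-n,\dots,n\}^d$ is also $\epsilon$-sparse. By Lemma \ref{chain}, replacing $A$ by this set changes the spin at the origin up to time $t_{k+1}$ with probability tending to 0 as $n\to\infty$. So (\ref{final}) holds for every $\epsilon$-sparse $A$.

Recall that $b_k=(2^k\kappa)^\gamma/(4k^2)$, that $\log r_{k+1}=O(2^k\kappa)$, and that $\gamma>\alpha>1$. Hence there is $k_0\geq1$, depending only on $d$ and $\alpha$, such that for $k\geq k_0$ the right side of (\ref{final}) is at most
$$2^{-k}\exp\big(-(\log t_{k+1})^\alpha\big).$$
Put $t_0=t_{k_0}$. Given $t\geq t_0$, let $k\geq k_0$ satisfy $t_k\leq t<t_{k+1}$. The probability of a disagreement at the origin at some time $s\geq t$ is at most
$$\sum_{i\geq k}P(F_i)\leq\exp\big(-(\log t_{k+1})^\alpha\big)\leq\exp\big(-(\log t)^\alpha\big),$$
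as required.
\end{pf}

\end{document}
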